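\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vd}{\vec{d}}

\begin{document}

\title{Converse of the Gopakumar--Vafa Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \emph{Mathematics Subject Classification.} Primary 53D45; Secondary 14N35, 53D20.}

\begin{abstract}
We show that integrality and finiteness are the only universal constraints on the Gopakumar--Vafa invariants. Every finite array of integers, in any number of variables, is the set of invariants of a closed symplectic six-manifold, in all genera and up to any given degree. With the grading by area, the manifold can be taken simply connected and Calabi--Yau.
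\end{abstract}

\maketitle

\section{Introduction and Main Theorem}

The Gopakumar--Vafa conjecture \cite{gv} predicts that the free energy of the topological string, a series with rational coefficients, is encoded by integers. In this paper we determine which integers can occur.

Let $(X,\omega)$ be a closed symplectic six-manifold. By a \emph{class} we mean an element $\beta$ of $H_2(X;\Z)$ modulo torsion, and $\omega\cdot\beta$ is its \emph{area}. For $\beta\neq0$ with $c_1(X)\cdot\beta=0$, let $N^g_\beta(X)$ be the Gromov--Witten invariant of genus $g$. The free energy is
\[
\F(X)=\sum_\beta \F_\beta(X)\,Q^\beta,\qquad
\F_\beta(X)=\sum_{g\geq0}N^g_\beta(X)\,g_s^{2g-2}.
\]
The Gopakumar--Vafa invariants $n^g_\beta(X)$ are defined by
\begin{equation}\label{gvform}
\F(X)=\sum_{\beta}\sum_{g\geq0}\sum_{m\geq1}
\frac{n^g_\beta(X)}{m}\Big(2\sin\frac{mg_s}{2}\Big)^{2g-2}Q^{m\beta}.
\end{equation}
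The numerical part of the conjecture is the statement
\begin{equation}\label{gvthm}
n^g_\beta(X)\in\Z,\qquad n^g_\beta(X)=0\ \text{ for fixed $\beta$ and $g\gg0$}.
\end{equation}

Konishi \cite{ko} proved (\ref{gvthm}) for the canonical bundles of toric surfaces, by finding the poles of the free energy and using a result of Peng \cite{pe}. Her argument applies to a series $\F^\gamma(q;\vec Q)$ attached to any tuple $\gamma$ of $r\geq 2$ integers, whether or not $\gamma$ comes from a surface. For closed symplectic six-manifolds, the integrality is a theorem of Ionel--Parker \cite{ip} and the finiteness is a theorem of Doan--Ionel--Walpuski \cite{diw}.

These results leave open whether (\ref{gvthm}) is the complete answer. Familiar examples show further patterns of signs, divisibility and vanishing. It is also natural to ask whether the non-geometric series $\F^\gamma$ can be told apart from the free energy of a manifold.

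\begin{definition}
Let $r,D\geq1$. For $\vd\in\Z_{\geq0}^r$ put $|\vd|=d_1+\dots+d_r$, and let $\Delta$ be the set of $\vd$ with $1\leq|\vd|\leq D$. An \emph{array} of rank $r$ and order $D$ is a family of integers $a^g_{\vd}$ $(g\geq0,\ \vd\in\Delta)$ of which only finitely many are nonzero.
\end{definition}

Our main result is the following converse of (\ref{gvthm}).

\begin{theorem}\label{main}
Let $a$ be an array of rank $r$ and order $D$. There exist a closed connected symplectic six-manifold $(X,\omega)$ with $[\omega]$ integral, and linearly independent classes $\beta_1,\dots,\beta_r$ of area one with $c_1(X)\cdot\beta_i=0$, such that
\[
n^g_{d_1\beta_1+\dots+d_r\beta_r}(X)=a^g_{\vd}\qquad(g\geq0,\ \vd\in\Delta).
\]
For every other class $\beta$ of area at most $D$, we have $\F_\beta(X)=0$.
\end{theorem}

We call $X$ \emph{Calabi--Yau} if $c_1(X)=0$. If in addition $[\omega]$ is integral, we write $N^g_d(X)$ and $n^g_d(X)$ for the sums of $N^g_\beta(X)$ and $n^g_\beta(X)$ over the classes of area $d$.

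\begin{theorem}\label{mainCY}
Let $a$ be an array of rank one and order $D$. There exists a closed, simply connected, symplectic Calabi--Yau six-manifold $X$ with $[\omega]$ integral such that
\[
n^g_d(X)=a^g_d\qquad(g\geq0,\ 1\leq d\leq D).
\]
\end{theorem}

As a consequence we find all polynomial identities and congruences among the Gromov--Witten invariants $N^g_d$. The statement is analogous to the Hattori--Stong theorem, by which the Riemann--Roch formula gives all congruences among Chern numbers.

\begin{cor}\label{corint}
Let $f$ be a polynomial with rational coefficients in the variables $N^g_d$. Consider its values on closed symplectic Calabi--Yau six-manifolds with $[\omega]$ integral.
\begin{enumerate}
\item They are all zero only if $f=0$.
\item They are all integers if and only if $f$ is an integral linear combination of products of binomial coefficients $\binom{n^g_d}{k}$.
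\end{enumerate}
\end{cor}

\begin{cor}\label{corko}
For every $\gamma\in\Z^r$ and every $D$, the series $\F^\gamma(e^{\sqrt{-1}g_s};\vec Q)$ of \cite{ko} agrees up to total degree $D$ with the free energy of a closed symplectic six-manifold, under $Q_i=Q^{\beta_i}$.
\end{cor}

\begin{remark}
A cutoff $D$ is unavoidable, since there are only countably many deformation classes of closed symplectic manifolds.

Theorem \ref{mainCY} is false for projective Calabi--Yau threefolds. If $H$ is ample on such a threefold, then $10H$ is very ample \cite{op}. So a curve of degree one has arithmetic genus at most $36$, and $n^g_1=0$ for $g>36$ by \cite{pt,pa}.

We do not know whether the manifold in theorem \ref{main} can be chosen Calabi--Yau, or projective.
\end{remark}

The invariants of a single curve are triangular with respect to the degree; this is also the algebraic mechanism of \cite{ip}. The difficulty is geometric. One has to put arbitrary curves into one closed manifold, exclude all other contributions, and control $c_1$ or the homology classes. We do this with circle actions whose reduced spaces are K3 surfaces.

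The idea of assembling a six-dimensional circle action from its reduced spaces is due to McDuff \cite{mc}, and the model at a critical level is that of Guillemin--Sternberg \cite{gs}. Karshon \cite{ka} showed that the reduced volume need not be log-concave, as it is in the K\"ahler case. Our paths use this freedom. K3 surfaces were used as reduced spaces by Cho \cite{cho} and Tolman \cite{to}. Other flexible constructions of non-K\"ahler Calabi--Yau threefolds are given by Fine--Panov \cite{fp} in the symplectic category and by Hashimoto--Sano \cite{hs} in the complex one.

The paper is arranged as follows. In section \ref{blocks} we attach a six-manifold, called a block, to a broken line in the K3 lattice. In section \ref{free} we compute the free energy of a block and show that it is additive under gluing. Section \ref{outline} reduces the problem to the existence of certain paths and proves theorem \ref{mainCY}. In section \ref{paths} we construct the paths and finish the proof of theorem \ref{main}. The appendix contains the proof of a lemma on K3 surfaces.

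\section{Blocks from Lattice Paths}\label{blocks}

The aim of this section is to construct blocks and describe their cohomology. All circle actions are actions of $\R/\Z$.

\subsection{Notations}
Let $L=U^{3}\oplus E_8(-1)^{2}$ be the K3 lattice. The $i$-th copy of $U$ has a basis $e_i,f_i$ with $e_i^2=f_i^2=0$ and $e_i\cdot f_i=1$. We set
\[
h_i=e_i+2f_i\quad(i=1,2,3),\qquad
\mathcal P=\{x\in L\otimes\R\mid x^2>0\}.
\]
The signature is $(3,19)$, so $\mathcal P$ is connected and is not convex. We orient the positive definite three-dimensional subspaces of $L\otimes\R$ in a continuous way.

A \emph{marked symplectic K3 surface} is a smooth K3 surface $S$ with a symplectic form which tames some complex structure, and with an isometry $H^2(S;\Z)\cong L$. We require that a K\"ahler class, followed by the real and imaginary parts of a holomorphic two-form, gives the chosen orientation.

We call $C\in L$ a \emph{curve class} if $C^2>0$, or if $C$ is primitive and $C^2\in\{0,-2\}$.

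\begin{lemma}\label{k3}
Let $x\in\mathcal P$.
\begin{enumerate}
\item There is a marked symplectic K3 surface of class $x$. It is unique up to a symplectomorphism preserving the marking.
\item If $C$ is a curve class and $x\cdot C>0$, its form tames a complex structure in which $C$ is represented by a smooth connected curve.
\end{enumerate}
\end{lemma}

The proof is in appendix \ref{appk3}. Note that there is no inequality of Hodge index type in 2. The area $x\cdot C$ may be small while $x^2$ and $C^2$ are large.

\subsection{Construction}

\begin{definition}
An \emph{admissible path} is a continuous map $x:[\tau_0,\tau_{M+1}]\to\mathcal P$, with integers $\tau_0<\dots<\tau_{M+1}$ and $M\geq1$, satisfying the following conditions.
\begin{enumerate}
\item $x(\tau_0)\in L$, and $x$ is linear on $[\tau_i,\tau_{i+1}]$ with slope $v_i\in L$.
\item $v_0=v_M=0$.
\item For $1\leq i\leq M$, the vector $C_i=v_{i-1}-v_i$ is a curve class and $x(\tau_i)\cdot C_i>0$.
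\end{enumerate}
We call $\tau_{i+1}-\tau_i$ the \emph{lengths}, $C_i$ the \emph{corners}, and $x(\tau_i)\cdot C_i$ the \emph{area} of the corner. The end points are denoted by $x_-$ and $x_+$.
\end{definition}

\begin{prop}\label{block}
For an admissible path there is a closed connected symplectic six-manifold $B$ with a semi-free Hamiltonian circle action, whose fixed components are the following.
\begin{enumerate}
\item The minimum $S_-$ and the maximum $S_+$, at the levels $\tau_0$ and $\tau_{M+1}$. They are marked symplectic K3 surfaces of classes $x_-$ and $x_+$ with trivial normal bundles.
\item For $1\leq i\leq M$, a surface $\Sigma_i$ at the level $\tau_i$, of genus $1+C_i^2/2$ and area $x(\tau_i)\cdot C_i$. Its normal bundle is the sum of a line bundle of weight $-1$ and degree $v_{i-1}\cdot C_i$ and a line bundle of weight $1$ and degree $-v_i\cdot C_i$.
\end{enumerate}
\end{prop}

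We call $B$ a \emph{block}.

\begin{proof}
Extend the path by constants beyond its ends. We first construct a model near any level $\tau$.

Let $v_-,v_+$ be the slopes to the left and right of $\tau$, and put $C=v_--v_+$. By lemma \ref{k3}, we can take $(S,\omega_S)$ of class $x(\tau)$, a tamed complex structure $J$, and a smooth connected curve of class $C$. The curve is taken to be empty if $C=0$. Let $\sigma$ be its equation, a section of $\mathcal O(C)$. Choose Hermitian line bundles $E_\pm$ with connections such that
\[
c_1(E_+)=-v_+,\qquad c_1(E_-)=v_-,
\]
and $E_+\otimes E_-$ is $\mathcal O(C)$ with a Chern connection. The connections define an almost complex structure on $E_+\oplus E_-$ for which the projection to $S$ and the product map to $\mathcal O(C)$ are holomorphic. Hence
\[
Z=\{(z_+,z_-)\in E_+\oplus E_-\mid z_+z_-=\sigma\}
\]
is a smooth almost complex submanifold. Let the circle act on $z_\pm$ with weights $\pm1$. The fixed set is the curve, with normal bundle $E_+\oplus E_-$.

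Put $\rho_\pm=\pi|z_\pm|^2$, and let $\theta_\pm$ be the connection forms of period one, so that $d\theta_\pm$ represents $-c_1(E_\pm)$. Consider
\[
\Omega=\omega_S+\epsilon\,d(\rho_+\theta_++\rho_-\theta_-),\qquad
\mu=\tau+\epsilon(\rho_+-\rho_-).
\]
The second term of $\Omega$ is positive on the fibres of $E_+\oplus E_-$. So for small $\epsilon>0$, the form $\Omega$ tames the almost complex structure on the compact set $Z\cap\{|\rho_+-\rho_-|\leq1\}$, and $\mu$ is a moment map.

On the level $\mu=\tau+s$ with $s>0$ we have $z_+\neq0$. The level is the circle bundle of $E_+$, and the restriction of $\Omega$ is
\[
\omega_S+s\,d\theta_++\epsilon\,d\big(\rho_-(\theta_++\theta_-)\big).
\]
The one-form in the last term descends to $S$. So the reduced class is $x(\tau)+sv_+=x(\tau+s)$.

The reduced form tames $J$. Indeed, let $\tilde u$ be the lift of a nonzero vector $u\in TS$ which is $\Omega$-orthogonal to the fibre of $Z\to S$. The corresponding lift of $Ju$ differs from $J\tilde u$ by a vector tangent to the fibre. So the reduced form takes the value $\Omega(\tilde u,J\tilde u)>0$ on $(u,Ju)$.

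The case $s<0$ is symmetric. Thus at each regular level $\tau'$ of the model, the reduced space is a marked symplectic K3 surface of class $x(\tau')$, and the Euler class is minus the slope.

Cover $[\tau_0,\tau_{M+1}]$ by the intervals of finitely many such models, and choose a regular level in each consecutive overlap. By lemma \ref{k3}.1, the two reduced spaces at that level are symplectomorphic by a map which respects the Euler classes. By the equivariant coisotropic neighbourhood theorem, the two models are isomorphic near that level, and we glue them. Finally we take symplectic cuts \cite{le} at $\tau_0$ and $\tau_{M+1}$.
\end{proof}

\subsection{Cohomology}

\begin{prop}\label{top}
Let $B$ be a block.
\begin{enumerate}
\item $B\setminus(S_-\cup S_+)$ is simply connected, $[\omega]$ is integral, and $c_1(B)$ is dual to $S_-+S_+$.
\item There is an isomorphism
\[
H^2(B;\Q)\to(L\otimes\Q)\oplus\Q^{M+1},\qquad\eta\mapsto(y;s_0,\dots,s_M),
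\]
such that
\[
\eta|_{S_-}=y,\qquad
\eta|_{S_+}=y+\sum_is_iv_i,\qquad
\eta\cdot\Sigma_j=\Big(y+\sum_{i<j}s_iv_i\Big)\cdot C_j .
\]
For $\eta=[\omega]$, the $s_i$ are the lengths of the path.
\end{enumerate}
\end{prop}

\begin{proof}
1. Put $\Sigma_0=S_-$ and $\Sigma_{M+1}=S_+$. The moment map is a perfect Morse--Bott function, and $\Sigma_1,\dots,\Sigma_{M+1}$ have index two. Hence $B$ is simply connected, and $H_2(B;\Z)$ is the direct sum of $H_2(S_-;\Z)$ and a free group on spheres $R_1,\dots,R_{M+1}$. Here $R_i$ is swept out by the orbits through a descending arc from $\Sigma_i$ to $S_-$.

The meridians of $S_\pm$ are orbits, which contract to a point of $\Sigma_1$ in the complement of $S_\pm$. So this complement is simply connected.

The area of $R_i$ is the integer $\tau_i-\tau_0$. The sums of the weights along $S_-$, $\Sigma_i$ $(1\leq i\leq M)$ and $S_+$ are $1$, $0$ and $-1$. So $c_1\cdot R_i=1$ for $i\leq M$ and $c_1\cdot R_{M+1}=2$. Also $c_1$ vanishes on $S_-$. These are the intersection numbers with $S_-+S_+$.

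2. Set $y=\eta|_{S_-}$ and $s_i=\eta\cdot(R_{i+1}-R_i)$, with $R_0=0$. This is an isomorphism by the above.

To check the formulas we may assume that $\eta$ is the class of a line bundle. As $B$ is simply connected, the action lifts to this bundle, and $s_i$ is the difference of its weights along $\Sigma_{i+1}$ and $\Sigma_i$. Normalize the lift to have weight zero along $\Sigma_j$. Between the two neighbouring critical levels the bundle then descends to the orbit space, which is the product of $S$ and an interval. Let $y_j\in L$ be its class there. Then $y_0=y$, $y_{M+1}=\eta|_{S_+}$, and $\eta\cdot\Sigma_j=y_j\cdot C_j$ for $1\leq j\leq M$.

Consecutive normalizations differ by a character of weight $s_j$, which descends to a power of the Euler line bundle. Hence $y_{j+1}-y_j=s_jv_j$, with the same sign as for $[\omega]$.
\end{proof}

\section{Free Energy}\label{free}

In this section we compute the free energy up to area $D$, first for a block and then for a manifold glued from several pieces. We put $\Lambda=D+1$.

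\subsection{Free Energy of a Block}

\begin{definition}
An admissible path is \emph{long} if $x_\pm\in\Lambda L$, all its lengths exceed $D$, and at most one corner has area $\leq D$. Such a corner is called \emph{small}.
\end{definition}

\begin{prop}\label{fblock}
Let $B$ be a block of a long path.
\begin{enumerate}
\item If there is no small corner, then $\F_\beta(B)=0$ for all $\beta$ of area $\leq D$.
\item Suppose that $C_j$ is small. Let $\Sigma=\Sigma_j$, and let $g$ be its genus. Then $c_1(B)\cdot\Sigma=0$, and $\F_\beta(B)=0$ for all $\beta$ of area $\leq D$ other than the positive multiples of $[\Sigma]$. Moreover
\[
\F_{[\Sigma]}(B)=(-1)^{v_{j-1}\cdot C_j+g-1}\Big(2\sin\frac{g_s}{2}\Big)^{2g-2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Choose an invariant compatible almost complex structure. We use virtual localization for Hamiltonian circle actions \cite{cl,hi}. It expresses $N^{g'}_\beta(B)$ as the sum, over the fixed loci in the space of stable maps, of the virtual integrals of the inverse Euler class of the virtual normal bundle.

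A nonconstant component of a fixed stable map either lies in a fixed component of $B$ or covers a gradient sphere. The area of a gradient sphere is a difference of critical levels, so it exceeds $D$. A nonconstant curve in $S_\pm$ has area at least $\Lambda$. So a nonconstant fixed map of area $\leq D$ must take values in the surface of a small corner. This proves the vanishing statements. The equality $c_1(B)\cdot\Sigma=0$ follows from proposition \ref{top}.1.

In the class $[\Sigma]$, the formula gives
\[
N^{g'}_{[\Sigma]}(B)=\int_{[\overline{\mathcal M}_{g'}(\Sigma,1)]^{\rm vir}}
e\big(-R^\bullet\pi_*f^*(E_+\oplus E_-)\big),
\]
where $\pi$ and $f$ are the universal curve and the universal map. These integrals were computed by Bryan--Pandharipande \cite{bp}. For line bundles of degrees $k_1,k_2$ and weights $t_1,t_2$, their generating series is
\[
t_1^{\,g-1-k_1}\,t_2^{\,g-1-k_2}\,g_s^{2g-2}
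\Big(\frac{\sin(g_s/2)}{g_s/2}\Big)^{k_1+k_2}.
\]
In our case $t_2=-t_1$, $k_1+k_2=2g-2$ and $k_2=v_{j-1}\cdot C_j$.
\end{proof}

\begin{example}
If $g=0$ and $v_{j-1}\cdot C_j=-1$, the normal bundle is $\mathcal O(-1)^{\oplus2}$ and we recover the value $n^0=1$ of the conifold. If $v_{j-1}\cdot C_j=0$, it is $\mathcal O\oplus\mathcal O(-2)$ and $n^0=-1$.
\end{example}

\subsection{Gluing}\label{gluing}

Let $X_1,\dots,X_n$ be closed symplectic six-manifolds with integral symplectic classes. Suppose that they contain disjoint symplectic K3 surfaces with trivial normal bundles, whose symplectic classes are divisible by $\Lambda$. We call these surfaces the \emph{ends}, and suppose that they are matched in pairs by symplectomorphisms.

For some small $\delta$, each end $S$ has a neighbourhood $S\times\mathbb D$, where $\mathbb D$ is a disc of area $\delta$. Let $X_i^\circ$ be the complement of these neighbourhoods in $X_i$. Join the two boundary components of each pair by a \emph{neck}
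\[
S\times(\R/\Z)\times[0,\Lambda+2\delta]
\]
with the product form. The result $X$ is Gompf's symplectic sum \cite{go} with long necks. We call it the \emph{sum} of the $X_i$.

Since $H_1(S)=0$, a two-cycle $A$ in $X$ can be arranged to meet each neck in a multiple of the cylinder $\{{\rm pt}\}\times(\R/\Z)\times[0,\Lambda+2\delta]$. Replacing the cylinders by discs gives cycles $A_i$ in $X_i$. Then
\begin{equation}\label{sumtop}
\omega\cdot A\equiv\sum_i\omega\cdot A_i \pmod\Lambda,\qquad
c_1(X)\cdot A=\sum_i\big(c_1(X_i)-[\text{ends of }X_i]\big)\cdot A_i .
\end{equation}
In particular $[\omega]$ is integral.

The vanishing of $H_1(S)$ also gives the following three facts.
\begin{itemize}
\item The map $H_2(X_i^\circ)\to H_2(X_i)$ is injective. Its image consists of the elements with zero intersection with every end. We call these \emph{interior}, and regard them also as classes of $X$.
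\item Every element of $H^2(X_i^\circ)$ extends to $X_i$.
\item Elements of $H^2(X_i)$ which agree on matched ends glue to an element of $H^2(X)$.
\end{itemize}

\begin{prop}\label{add}
Up to terms of area $>D$,
\[
\F(X)=\sum_i\ \sum_{\beta\ \text{\rm interior}}\F_\beta(X_i)\,Q^\beta .
\]
\end{prop}

\begin{proof}
Choose tame almost complex structures on the $X_i$ which are products near each $S\times\overline{\mathbb D}$ and agree on matched ends. Extend them over the necks as products.

Suppose that a nonconstant stable map to $X$ meets the interior of a neck. Then so does one of its nonconstant components. Consider the projection of this component to the open annulus. It is a proper holomorphic map. If it is somewhere nonconstant, it is surjective, and the area is at least $\Lambda$. Otherwise the component lies in a copy of $S$, and again the area is at least $\Lambda$. So every nonconstant stable map of area $\leq D$ lies in one $X_i^\circ$.

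Now take a nonconstant stable map to $X_i$ of area $\leq D$ in an interior class. Its projection to each disc $\mathbb D$ has degree zero, so it is locally constant. As before, the map lies in $X_i^\circ$.

The two moduli spaces therefore coincide, and the almost complex structures agree near the images of all their maps. So their virtual classes agree.
\end{proof}

\subsection{Pencils}\label{pencils}

Besides blocks we need two projective pieces. Let $V$ be $\PP^3$ or $\PP^1\times\PP^2$. Let $Y\subset V\times\PP^1$ be the total space of a general anticanonical pencil, that is, the blow-up of $V$ along the base curve. We say that $Y$ has \emph{type I} or \emph{type II} accordingly. Any number of smooth fibres $S$ can serve as ends.

We have $c_1(Y)=[S]$. The complement of one fibre is simply connected, because an exceptional line meets $S$ once. The image of $H^2(Y;\Q)$ in $H^2(S;\Q)$ is $H^2(V;\Q)$, and the resulting map $H^2(Y;\Q)\to H^2(V;\Q)$ does not depend on the fibre.

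The lattice $H^2(V;\Z)$ is primitive in $H^2(S;\Z)$. Primitive embeddings into $L$ of an even lattice of rank at most two are unique up to isometry \cite[Chapter 14]{hu}. So we can choose the markings as follows.
\begin{itemize}
\item In type I, the hyperplane class $h$ is any one of $h_1,h_2,h_3$.
\item In type II, the two hyperplane classes are $b_1=e_1$ and $b_2=3f_1+e_2+f_2$.
\end{itemize}
The orientation is corrected, if necessary, by $-1$ on an unused copy of $U$.

For an ample class $H$ on $V$, we give $Y$ a K\"ahler form of class $\Lambda(H+[S])$. Its fibres have class $\Lambda H$. All areas are multiples of $\Lambda$, so $Y$ contributes nothing in proposition \ref{add}.

\section{Proof of Main Theorem: Outline}\label{outline}

The proof rests on the following supply of blocks.

\begin{prop}\label{curveblock}
Let $g\geq0$, $1\leq A\leq D$ and $\varepsilon=\pm1$. Let $x_-$ and $x_+$ be positive integral multiples of $\Lambda h_1$ and $\Lambda h_2$. There is a long path from $x_-$ to $x_+$ with a small corner, whose block $B$ and surface $\Sigma$ have the following properties.
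\begin{enumerate}
\item $\Sigma$ has area $A$, and $\F_{[\Sigma]}(B)=\varepsilon\,(2\sin\frac{g_s}{2})^{2g-2}$.
\item If $\eta\in H^2(B;\Q)$ satisfies $\eta|_{S_-}=c\,x_-$ and $\eta|_{S_+}\in\Q x_+$, then $\eta\cdot\Sigma=cA$.
\end{enumerate}
\end{prop}

We call $B$ a \emph{curve block}. The proposition is proved in subsection \ref{cb}.

For each triple $(g,\vd,\varepsilon)$ with $\vd\in\Delta$, fix a curve block with $A=|\vd|$. We attach to it the array whose entry at $(g',m\vd)$ is $n^{g'}_{m[\Sigma]}(B)$, for $m|\vd|\leq D$, and whose other entries are zero. This is an array by (\ref{gvthm}), that is, by \cite{ip,diw} applied to $B$.

\begin{lemma}\label{tri}
Every array is a finite sum, with repetitions, of arrays of these blocks. Any prescribed finite set of the blocks can be included in the sum.
\end{lemma}

\begin{proof}
By propositions \ref{fblock} and \ref{curveblock}.1, the array of $(g,\vd,\varepsilon)$ has the entry $\varepsilon$ at $(g,\vd)$, and its other nonzero entries have total degree greater than $|\vd|$. Both signs are available. So by subtracting finitely many of these arrays we can remove all entries of the lowest total degree from a given array. After at most $D$ steps nothing is left. For the last statement, subtract the prescribed arrays first.
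\end{proof}

By proposition \ref{add}, it only remains to glue these blocks in a suitable way.

\begin{proof}[Proof of theorem \ref{mainCY}]
Use curve blocks with $x_-=\Lambda h_1$ and $x_+=\Lambda h_2$. Write $a$ as the sum of the arrays of $B_1,\dots,B_n$. By lemma \ref{k3} and subsection \ref{pencils}, all their ends are symplectomorphic to a fibre of class $\Lambda h$ in a pencil $Y$ of type I. Let $X$ be the sum of the chain
\[
Y\ \text{---}\ B_1\ \text{---}\ \cdots\ \text{---}\ B_n\ \text{---}\ Y .
\]
Each piece is simply connected after the removal of its ends, so $X$ is simply connected. In particular $H^2(X;\Z)$ is torsion free.

On each piece $c_1$ is dual to the union of the ends. So $c_1(X)=0$ by (\ref{sumtop}).

By propositions \ref{fblock} and \ref{add}, the free energy of $X$ up to area $D$ is the sum of those of the blocks. Since (\ref{gvform}) is linear, $n^g_d(X)=a^g_d$.
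\end{proof}

\begin{proof}[Proof of corollary \ref{corint}]
By (\ref{gvform}), the variables $N^g_d$ and $n^g_d$ are related by a unitriangular linear substitution. So $f$ is a polynomial in finitely many $n^g_d$. These are integers by \cite{ip}, and they take all integer values independently by theorem \ref{mainCY}. This gives 1. It also gives 2, because the polynomials which are integral on $\Z^n$ are spanned by the products of binomial coefficients.
\end{proof}

In the chain above, the small surfaces have the right areas, but their homology classes need not satisfy any relation. For theorem \ref{main}, every surface labelled by $\vd$ must have the class $\sum d_i\beta_i$. We achieve this by replacing the chain with a graph. Each pencil of type I carries one linear function on $H^2(X;\Q)$, and the pencils of type II will force one such function to be the sum of two others. This is carried out in the next section.

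\section{Paths and Homology Classes}\label{paths}

We construct two kinds of long paths, and then complete the proof. Fix distinct odd primes $p_1,p_2,p_3>D$. Each path begins and ends with a constant segment of length $\Lambda$, which we do not mention again.

\subsection{Curve Blocks}\label{cb}

\begin{proof}[Proof of proposition \ref{curveblock}]
Put
\[
P=e_3+Af_3,\qquad C=e_3+e_1+(g-1)f_1 .
\]
Then $P^2>0$, $P\cdot C=A$ and $C^2=2g-2$. Since $C\cdot f_3=1$, the vector $C$ is primitive, so it is a curve class. The vectors $h_1,h_2,P$ are mutually orthogonal, and $h_1,h_2,P,C$ are linearly independent.

For $v\in L$, consider the path
\[
x_-\ \longrightarrow\ P-p_2v\ \longrightarrow\ P\ \longrightarrow\ P+p_2(v-C)\ \longrightarrow\ x_+
\]
with lengths $p_1,p_2,p_2,p_3$. Its slopes are
\[
v_1=\frac{P-p_2v-x_-}{p_1},\quad v_2=v,\quad v_3=v-C,\quad
v_4=\frac{x_+-P-p_2(v-C)}{p_3}.
\]
The integrality of $v_1$ and $v_4$ fixes $v$ modulo $p_1$ and modulo $p_3$. The equation
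\[
(-1)^{v\cdot C+g-1}=\varepsilon
\]
is a solvable condition on $v$ modulo $2$. By the Chinese remainder theorem there is a common solution $v^0$, and we may take it outside the span of $h_1,h_2,P,C$. Put
\[
v=v^0+2p_1p_3T\,(h_1-h_2)
\]
for a large integer $T$.

As $T\to\infty$, the direction of $v$ tends to that of $h_1-h_2$. This vector spans a positive definite plane with each of $h_1$, $h_2$ and $P$. So for large $T$ the two end points of each segment span a positive definite plane, and the path lies in $\mathcal P$.

The third corner is $C$, and its area is $A$. Up to terms bounded independently of $T$, the other corners and their positions are
\[
\begin{array}{c|cccc}
i&1&2&4&5\\ \hline
C_i&\frac{p_2}{p_1}v&-(1+\frac{p_2}{p_1})v&(1+\frac{p_2}{p_3})v&-\frac{p_2}{p_3}v\\
x(\tau_i)&x_-&-p_2v&p_2v&x_+
\end{array}
\]
where the entries $x_\pm$ are exact. We have $v^2\to+\infty$, $x_-\cdot v\to+\infty$ and $x_+\cdot v\to-\infty$. So the squares and the areas of these four corners tend to $+\infty$. For large $T$ the path is therefore admissible and long, and 1 follows from proposition \ref{fblock}.

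We prove 2. The span of the slopes is spanned by $v$, $C$, $P-x_-$ and $x_+-P$. Since $v,C,P,h_1,h_2$ are independent, the four slopes are independent, and their span meets $\Q h_1+\Q h_2$ in the line $\Q(x_+-x_-)$.

By proposition \ref{top}.2, the vector $\eta|_{S_+}-c\,x_-=\sum s_iv_i$ lies on this line. So it equals $c(x_+-x_-)$. By independence, $s_1,\dots,s_4$ are $c$ times the lengths. The formula for $\eta\cdot\Sigma_3$ now gives $cA$.
\end{proof}

\subsection{Linking Blocks}

Let $W=\Q b_1+\Q b_2$. It is orthogonal to $h_3$.

\begin{prop}\label{link}
Let $x_-\in W\cap\Lambda L$ with $x_-^2>0$, let $x_+$ be a positive integral multiple of $\Lambda h_3$, and let $w\in W\cap L$. There is a long path from $x_-$ to $x_+$ without a small corner, whose block $B$ has the following property.

A pair $(y_-,y_+)\in W\times\Q h_3$ is the restriction of an element of $H^2(B;\Q)$ to $(S_-,S_+)$ if and only if
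\[
y_+=c\,x_+,\qquad y_-\in c\,x_-+\Q w\qquad\text{for some }c\in\Q .
\]
\end{prop}

We call $B$ a \emph{linking block} with kernel $w$.

\begin{proof}
Choose $P^0\in L$ outside $W+\Q h_3$ with
\[
P^0\equiv x_-\pmod{p_1},\qquad P^0+p_2w\equiv x_+\pmod{p_3}.
\]
Put $P=P^0-p_1p_3T(x_-+x_+)$. The path
\[
x_-\ \longrightarrow\ P\ \longrightarrow\ P+p_2w\ \longrightarrow\ x_+
\]
with lengths $p_1,p_2,p_3$ has integral slopes.

The vectors $x_\pm$ span a positive definite plane. So, as before, the first and last segments lie in $\mathcal P$ for large $T$. So does the middle one, which stays at bounded distance from $P$.

Up to bounded terms, the four corners are $-P/p_1$, $P/p_1$, $P/p_3$ and $-P/p_3$. Since $P^2\to+\infty$ and $x_\pm\cdot P\to-\infty$, their squares and areas tend to $+\infty$. So the path is long and has no small corner.

The span of the slopes is spanned by $P-x_-$, $w$ and $x_+-x_-$. It meets $W+\Q h_3$ in $\Q w+\Q(x_+-x_-)$. By proposition \ref{top}.2, a pair is a restriction exactly when $y_+-y_-$ lies in the span of the slopes. This is the stated condition.
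\end{proof}

\subsection{Proof of Theorem \ref{main}}

We may assume $D\geq2$, extending the array by zero if necessary. Let $\vec\epsilon_1,\dots,\vec\epsilon_r$ be the standard basis of $\Z^r$.

For the triple $(g,\vd,\varepsilon)$ we use a curve block with $x_-=\Lambda|\vd|h_1$ and $x_+=\Lambda h_2$. By lemma \ref{tri}, the array $a$ is the sum of the arrays of a finite list of such blocks, and we may assume that every $\vec\epsilon_i$ occurs as a degree in the list. We form the following sum $X$.
\begin{enumerate}
\item For each $\vd\in\Delta$, take a pencil $Y_{\vd}$ of type I with fibres of class $\Lambda|\vd|h$.
\item For each $\vd$ with $|\vd|\geq2$, choose a decomposition $\vd=\vd\,'+\vd\,''$ in $\Delta$. Take a pencil $Y'_{\vd}$ of type II with fibres of class $\Lambda(|\vd\,'|b_1+|\vd\,''|b_2)$. Join it to $Y_{\vd\,'}$, $Y_{\vd\,''}$ and $Y_{\vd}$ by three linking blocks, with kernels $b_2$, $b_1$ and $b_1-b_2$ respectively.
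\item For each curve block of degree $\vd$ in the list, attach $S_-$ to $Y_{\vd}$ and attach $S_+$ to a new pencil of type I.
\end{enumerate}
Every attachment uses a new fibre, marked as in subsection \ref{pencils}, and a symplectomorphism given by lemma \ref{k3}. Since $D\geq2$, the manifold $X$ is connected.

We now determine the classes of the small surfaces. Let $\eta\in H^2(X;\Q)$. Write its restrictions to the fibres of $Y_{\vd}$ and $Y'_{\vd}$ as
\[
\Lambda u_{\vd}\,h\qquad\text{and}\qquad\Lambda(u'b_1+u''b_2).
\]
By proposition \ref{link}, the three linking blocks at $Y'_{\vd}$ impose exactly the conditions
\[
u'=u_{\vd\,'},\qquad u''=u_{\vd\,''},\qquad u'+u''=u_{\vd}.
\]
Put $u_i=u_{\vec\epsilon_i}$. By induction on $|\vd|$, we get $u_{\vd}=\sum_id_iu_i$.

Let $\Sigma$ be the small surface of a curve block of degree $\vd$. Proposition \ref{curveblock}.2 applies with $c=u_{\vd}/|\vd|$, and gives
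\begin{equation}\label{pairing}
\eta\cdot\Sigma=\sum_id_iu_i .
\end{equation}

Conversely, every $(u_1,\dots,u_r)\in\Q^r$ comes from some $\eta$. Indeed, define classes on the pencils of 1 and 2 by the formulas above, and extend them over the linking blocks by proposition \ref{link}. On a curve block and its new pencil take $(u_{\vd}/|\vd|)[\omega]$. These classes agree on matched ends, so they glue.

Let $\beta_i$ be the class of a small surface of degree $\vec\epsilon_i$. It has area one, and $c_1(X)\cdot\beta_i=0$. We have $\eta\cdot\beta_i=u_i$, so the $\beta_i$ are linearly independent. By (\ref{pairing}), every small surface of degree $\vd$ has the class $\sum d_i\beta_i$.

The pencils and the linking blocks contribute nothing up to area $D$. So by propositions \ref{fblock} and \ref{add}, the free energy of $X$ up to area $D$ is the sum of the free energies of the curve blocks, with $[\Sigma]$ replaced by $\sum d_i\beta_i$. Its Gopakumar--Vafa invariants are the sum of the arrays of these blocks, which is $a$. This completes the proof. \qed

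\begin{proof}[Proof of corollary \ref{corko}]
By \cite{ko,pe}, the numbers defined from $\F^\gamma$ by (\ref{gvform}) are integers, and they vanish for large $g$ in each degree. Apply theorem \ref{main} to those of total degree at most $D$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{k3}}\label{appk3}

We use the Torelli theorem and the surjectivity of the period map in the following form (see \cite[\S12.K]{be} and \cite{hu}). Let $\Pi\subset L\otimes\R$ be a positive definite three-dimensional subspace which is not orthogonal to any vector of square $-2$ in $L$. Then $\Pi$ is the space of parallel two-forms of a marked hyperk\"ahler K3 surface. This surface is unique up to scale and marked isometry, and locally in $\Pi$ these surfaces form smooth families.

1. Let $\mathcal G_x$ be the set of such $\Pi$ containing $x$. It is obtained from the Grassmannian of positive planes in $x^\perp$ by removing a locally finite union of submanifolds of codimension two. So it is nonempty and connected.

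For $\Pi\in\mathcal G_x$, the parallel form of class $x$ is a K\"ahler form. This proves the existence. By Moser's theorem, its marked symplectomorphism class is locally constant in $\Pi$, and hence constant.

For the uniqueness, it remains to show that a symplectic form $\omega$ of class $x$ which tames a complex structure $J$ is isotopic to such a parallel form. Let $x^{1,1}$ be the $(1,1)$-part of $x$. The form $\omega^{1,1}$ is positive, and harmonic projection does not increase the $L^2$ norm of $\omega^{2,0}$. Comparing the two decompositions of $x^2=\int\omega^2$ gives
\[
(x^{1,1})^2\geq\int(\omega^{1,1})^2>0 .
\]
Also $x^{1,1}$ is positive on every K\"ahler class and on every curve. So it is a K\"ahler class \cite[Chapter 8]{hu}.

Let $\omega_0$ be its Ricci-flat representative. Write $x=[\omega_0]+[{\rm Re}\,\varphi]$ with $\varphi$ a holomorphic two-form. The form $\omega_0+{\rm Re}\,\varphi$ is parallel and tames $J$. So the segment joining it to $\omega$ consists of cohomologous symplectic forms, and Moser's theorem applies.

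2. For $\Pi\in\mathcal G_x$, let $\kappa$ be the orthogonal projection of $C$ to $\Pi$. Then $x\cdot\kappa=x\cdot C>0$. Let $J$ be the parallel complex structure with K\"ahler class proportional to $\kappa$. The parallel form of class $x$ has a positive component along the K\"ahler form of $J$, so it tames $J$.

A vector $y\in L$ has type $(1,1)$ for $J$ exactly when
\[
y-\frac{x\cdot y}{x\cdot C}\,C
\]
is orthogonal to $\Pi$. Unless this vector is zero, this is a nowhere dense closed condition on $\Pi$. So for a very general $\Pi$, the Picard lattice is $L\cap\Q C$.

By Riemann--Roch and $\kappa\cdot C>0$, the class $C$ is effective. If $C^2=-2$, it is the class of a smooth rational curve. If $C^2\geq0$, there are no $(-2)$-curves, and the linear system $|C|$ is free from base points. Its general member is smooth, and it is connected because $C^2>0$ or $C$ is primitive \cite[Chapters 2 and 17]{hu}. \qed

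\begin{thebibliography}{99}

\bibitem{be} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{bp} J. Bryan and R. Pandharipande, The local Gromov--Witten theory of curves, J. Amer. Math. Soc. \textbf{21} (2008), 101--136.

\bibitem{cl} B. Chen and A.-M. Li, Symplectic virtual localization of Gromov--Witten invariants, arXiv:math/0610370.

\bibitem{cho} Y. Cho, Hard Lefschetz property of symplectic structures on compact K\"ahler manifolds, Trans. Amer. Math. Soc. \textbf{368} (2016), 8223--8248.

\bibitem{diw} A. Doan, E.-N. Ionel and T. Walpuski, The Gopakumar--Vafa finiteness conjecture, arXiv:2103.08221.

\bibitem{fp} J. Fine and D. Panov, The diversity of symplectic Calabi--Yau 6-manifolds, J. Topol. \textbf{6} (2013), 644--658.

\bibitem{go} R. Gompf, A new construction of symplectic manifolds, Ann. of Math. \textbf{142} (1995), 527--595.

\bibitem{gv} R. Gopakumar and C. Vafa, M-theory and topological strings II, arXiv:hep-th/9812127.

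\bibitem{gs} V. Guillemin and S. Sternberg, Birational equivalence in the symplectic category, Invent. Math. \textbf{97} (1989), 485--522.

\bibitem{hs} K. Hashimoto and T. Sano, Examples of non-K\"ahler Calabi--Yau 3-folds with arbitrarily large $b_2$, Geom. Topol. \textbf{27} (2023), 131--152.

\bibitem{hi} A. Hirschi, Properties of Gromov--Witten invariants defined via global Kuranishi charts, arXiv:2312.10625.

\bibitem{hu} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{ip} E.-N. Ionel and T. Parker, The Gopakumar--Vafa formula for symplectic manifolds, Ann. of Math. \textbf{187} (2018), 1--64.

\bibitem{ka} Y. Karshon, Example of a non-log-concave Duistermaat--Heckman measure, Math. Res. Lett. \textbf{3} (1996), 537--540.

\bibitem{ko} Y. Konishi, Pole structure of topological string free energy, Publ. Res. Inst. Math. Sci. \textbf{42} (2006), 173--219.

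\bibitem{le} E. Lerman, Symplectic cuts, Math. Res. Lett. \textbf{2} (1995), 247--258.

\bibitem{mc} D. McDuff, The moment map for circle actions on symplectic manifolds, J. Geom. Phys. \textbf{5} (1988), 149--160.

\bibitem{op} K. Oguiso and T. Peternell, On polarized canonical Calabi--Yau threefolds, Math. Ann. \textbf{301} (1995), 237--248.

\bibitem{pt} R. Pandharipande and R. P. Thomas, Stable pairs and BPS invariants, J. Amer. Math. Soc. \textbf{23} (2010), 267--297.

\bibitem{pa} J. Pardon, Universally counting curves in Calabi--Yau threefolds, arXiv:2308.02948.

\bibitem{pe} P. Peng, A simple proof of Gopakumar--Vafa conjecture for local toric Calabi--Yau manifolds, Comm. Math. Phys. \textbf{276} (2007), 551--569.

\bibitem{to} S. Tolman, Non-Hamiltonian actions with isolated fixed points, Invent. Math. \textbf{210} (2017), 877--910.

\end{thebibliography}

\end{document}
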